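# Total pathwise nonuniqueness for the SPDEs of super-Brownian motions with immigration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen proved that the SPDE of a one-dimensional super-Brownian motion with immigration has two nonnegative solutions which share a white noise and differ with positive probability. We prove that no nonconstant functional of the solution is a function of the noise. Moreover, for almost every realization of the noise, the conditional law of the solution charges every neighborhood of the zero path and has no atoms. The first two properties also hold for a solution with noise coefficient $u^\gamma$ for every $0<\gamma<3/4$, which is the optimal range, and more generally under an integral condition on the coefficient.

## 1. Introduction

This paper concerns the SPDE
$$
\partial_tX=\tfrac12\Delta X+\psi(x)+\sigma(X)\dot W,\qquad X\ge0,\qquad X_0=0. \tag{1.1}
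$$
Here $W$ is a space-time white noise on $\mathbb R_+\times\mathbb R$. The immigration function $\psi$ is continuous, nonnegative, compactly supported and not identically zero. For $\sigma(u)=\sqrt u$, the solution is the density of a population that starts from nothing, receives immigrants at rate $\psi$, and otherwise evolves as a super-Brownian motion (see Perkins [14]). Chen [3] proved that the noise does not determine this population. We show that the noise determines no feature of it.

We first fix the definitions. Throughout, $\sigma:\mathbb R_+\to\mathbb R_+$ is continuous, has at most linear growth, and satisfies $\sigma(0)=0$. Let $C_{\rm rap}$ be the space of continuous functions $f$ with $|f|_\lambda=\sup_xe^{\lambda|x|}|f(x)|<\infty$ for all $\lambda>0$, and put $\|f\|_{\rm rap}=\sum_{\lambda=1}^\infty2^{-\lambda}(|f|_\lambda\wedge1)$. We write $f(\phi)=\int f\phi\,dx$ and $f(I)=f(1_I)$.

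A *solution* of (1.1) consists of a filtration $(\mathcal G_t)$ satisfying the usual conditions, a $(\mathcal G_t)$-white noise $W$, and a nonnegative adapted continuous $C_{\rm rap}$-valued process $X$ such that
$$
X_t(\phi)=\int_0^tX_s(\tfrac12\Delta\phi)\,ds+t\psi(\phi)+\int_0^t\!\!\int\phi\,\sigma(X)\,dW,\qquad \phi\in C_c^\infty(\mathbb R). \tag{1.2}
$$

Let us recall the earlier work on uniqueness. For $\sigma(u)=\sqrt u$, the law of $X$ is unique by the classical duality argument (see [3, 14]). For $\sigma(u)=u^\gamma$, pathwise uniqueness and strong existence were proved by Mytnik and Perkins [13] for $\gamma\in(3/4,1]$, and by Li, Xiong and Yang [8] for $\gamma\in[3/4,1]$.

In the other direction, Mueller, Mytnik and Perkins [10] proved nonuniqueness among signed solutions for $\gamma<3/4$ and $\psi=0$. For (1.1), two solutions with the same noise and $\mathbb P(X\ne Y)>0$ were constructed by Burdzy, Mueller and Perkins [2] for $\gamma<1/2$ and by Chen [3] for $\gamma=1/2$. Recently, Li and Sun [7] constructed such a pair for super-Brownian motion without immigration, started from a tent function. See also the preprints [17, 18].

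These theorems decide whether the whole solution is a function of the noise. They leave open what the noise does determine. It might, for example, determine the total mass, or force the population to be present at certain places. We consider three properties of a solution $(X,W)$.

* **(P1)** For all $T,\delta>0$ and every finite set $D\subset\mathbb R_+\times\mathbb R$,
$$\mathbb P\Big(\sup_{t\le T}\|X_t\|_{\rm rap}<\delta,\ X=0\text{ on }D\ \Big|\ W\Big)>0\quad\text{a.s.}$$
* **(P2)** If $F(X)=G(W)$ a.s. for real Borel functionals $F$ and $G$, then $F(X)$ is a.s. constant.
* **(P3)** For every $t>0$, the conditional law of $(X_s)_{s\le t}$ given $W$ a.s. has no atoms.

**Theorem 1 (Total pathwise nonuniqueness).** *Let $\sigma(u)=\sqrt u$. Every solution of (1.1) has properties (P1)–(P3). Consequently, there are two solutions $X,Y$ driven by the same white noise such that*

* *almost surely, $X$ and $Y$ differ on $[0,t]$ for every $t>0$, and*
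* *$\mathbb P(F(X)\ne F(Y))>0$ for every real Borel functional $F$ such that $F(X)$ is not a.s. constant.*

Thus almost every realization of the noise is compatible with an arbitrarily small population, although $\mathbb EX_t(1)=t\psi(1)$ for every solution.

The proof does not use the branching property. It applies whenever, for some $u_0>0$,
$$
\int_0^{u_0}\frac{u^2}{\sigma_*(u)^4}\,du<\infty,\qquad\text{where }\sigma_*(u)=\min_{[u,u_0]}\sigma. \tag{1.3}
$$

**Theorem 2.** *Assume (1.3).*

*(a) Equation (1.1) has a solution with properties (P1) and (P2).*

*(b) For every $N$, there are $N$ solutions driven by the same noise such that, almost surely, any two of them differ on $[0,t]$ for every $t>0$.*

*(c) If the law of $X$ is unique, then every solution has properties (P1)–(P3).*

For $\sigma(u)=u^\gamma$, condition (1.3) holds exactly when $\gamma<3/4$. Together with the uniqueness theorem of [8], this gives an all-or-nothing law.

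**Corollary 3.** *Let $\sigma(u)=u^\gamma$ with $0<\gamma\le1$. If $\gamma\ge3/4$, then every solution is a function of its noise. If $\gamma<3/4$, then there is a solution of which no nonconstant functional is a function of the noise.*

To our knowledge, (P1) and (P2) are new for every coefficient. The closest antecedent we know is one-dimensional: Warren [16] computed the law of sticky Brownian motion given its driving Brownian motion, and that law has an atom at zero. We do not treat nonzero initial values or $\psi=0$, and we claim optimality of (1.3) only among powers.

We now describe the method. Let $h(\rho)$ be the height at which noise and diffusion balance on the spatial scale $\rho$. Immigrant clusters of diameter about $\rho$ fill a fraction of space-time of order $\kappa(\rho)=\rho^2/h(\rho)$. Condition (1.3) makes these fractions summable over dyadic scales.

Following Chen, we approximate the immigration by interlaced pulses. We give the pulses colors, so that each color alone approximates the full immigration. In the limit we obtain an ordered family of solutions with one noise, in which the color can be chosen separately in each space-time block. Two colors rarely both leave mass in a small block. Order and conservation of mean mass reduce this fact to an estimate for two single pulses. We prove that estimate by size-biasing one cluster, an idea taken from [10, 3], and by a version of the support arguments of Mueller and Perkins [11] and Krylov [5].

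The main step is a selection. In each block we keep the color that leaves less mass at the end of the block. This choice anticipates the noise, but its outcome is always one of finitely many true solutions. It removes almost all immigration, except near the support of the population already present. That support is controlled linearly by the immigration that escaped earlier, so a Gronwall argument shows that almost none escapes. (For a related phenomenon, concerning drifts that act only on the support, see Barnes, Mytnik and Sun [1].) This proves (P1), and (P2) then follows by martingale representation.

Section 2 introduces the ordered family. Section 3 compares two colors in one block. Section 4 carries out the selection and proves the theorems. The family is constructed in Section 5, and the support estimates are proved in Section 6.

## 2. Approximating solutions

We assume (1.3) from now on and fix a number $N\ge2$ of colors. Constants $C$ depend only on $\psi$, $\sigma$, $u_0$ and $N$, unless subscripts indicate otherwise. We write $\|\psi\|$ for the supremum of $\psi$.

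### 2.1. The noise coefficient

**Lemma 2.1.** *There is a continuous function $\omega$ on $\mathbb R_+$, positive on $(0,\infty)$, such that $\omega\le\sigma$ on $[0,u_0]$ and*
$$
\lambda^{5/8}\le\omega(\lambda u)/\omega(u)\le\lambda^{7/8},\qquad\lambda\ge1,\ u>0. \tag{2.1}
$$
*For each $\rho>0$, the equation $\rho\,\omega(h)^2=h^2$ has a unique positive solution $h(\rho)$. The function $\kappa(\rho)=\rho^2/h(\rho)$ changes by a factor of at most $4$ on any interval $[\rho,2\rho]$, and $\sum_{n\in\mathbb Z}\kappa(2^n)<\infty$.*

*Proof.* Put $\omega(0)=0$ and $\omega(u)=(u^3/a(u))^{1/4}$ for $u>0$, where
$$
a(u)=12\int_0^{u_0}\min\{u/v,v/u\}^{1/2}\,v^2\sigma_*(v)^{-4}\,dv .
$$
For $\lambda\ge1$ we have $\lambda^{-1/2}\le a(\lambda u)/a(u)\le\lambda^{1/2}$, which gives (2.1). For $u\le u_0$, restricting the integral to $[u/2,u]$ gives $a(u)\ge u^3\sigma(u)^{-4}$, that is, $\omega(u)\le\sigma(u)$. By (1.3) and Fubini's theorem, $\int_0^\infty a(u)\,du/u<\infty$.

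The equation for $h$ reads $\rho^2=h\,a(h)$. It therefore has a unique solution, and $\lambda^{4/3}\le h(\lambda\rho)/h(\rho)\le\lambda^4$ for $\lambda\ge1$. This gives the bound on the variation of $\kappa$. Finally,
$$\kappa(\rho)=a(h(\rho))\le C\int_{h(\rho)}^{2h(\rho)}a(u)\,\frac{du}u,$$
and these intervals are disjoint for $\rho=2^n$, $n\in\mathbb Z$. ∎

Set
$$\mathcal K(R)=\sum_{n\in\mathbb Z:\,2^n\le R}\kappa(2^n),$$
so that $\mathcal K(R)\to0$ as $R\to0$. We work with the coefficient $\bar\sigma=\sigma\vee\omega$, which has linear growth and equals $\sigma$ on $[0,u_0]$. We return to $\sigma$ in Section 4.2.

### 2.2. Solutions with sources

A *source* is a bounded Borel function $g\ge0$ on $\mathbb R_+\times\mathbb R$ that vanishes for large $|x|$. A *solution with source $g$* is a solution of (1.1) with $(\psi,\sigma)$ replaced by $(g,\bar\sigma)$. We extend it by zero to negative times.

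We recall some standard facts (see Shiga [15, Sections 2 and 6]). Let $P_t$ be the heat semigroup and $p_t$ its kernel. A solution has moments bounded on $[0,T]\times\mathbb R$ and satisfies
$$
X_t=P_{t-s}X_s+\int_s^tP_{t-v}g_v\,dv+\Xi_s(t,\cdot),\qquad \Xi_s(t,x)=\int_s^t\!\!\int p_{t-v}(x-y)\bar\sigma(X)\,dW. \tag{2.2}
$$
In particular, for bounded Borel $\phi$,
$$
\mathbb E[X_t(\phi)\mid\mathcal G_s]=X_s(P_{t-s}\phi)+\int_s^tg_v(P_{t-v}\phi)\,dv. \tag{2.3}
$$
Burkholder's inequality bounds the $L^p$ norms of the increments of $\Xi_s$ by $C_{p,T}|z-z'|^{1/4}$ for $|z-z'|\le1$. Kolmogorov's criterion then gives, for $s\le T$ and $q\le1$,
$$
\mathbb E\sup_{s\le t\le s+2q,\ |x|\le R}|\Xi_s(t,x)|^{32}\le C_{R,T}\,q^2 . \tag{2.4}
$$
These bounds use only the moment bounds on the integrand $\bar\sigma(X)$.

Since the paths lie in $C_{\rm rap}$, cutting off the test function $1$ shows that $\int_0^t\!\int\bar\sigma(X)^2<\infty$ a.s. Hence, for smooth $\phi(s,x)$ bounded together with its derivatives,
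$$
X_t(\phi_t)-\int_0^t\big[X_s(\partial_s\phi_s+\tfrac12\Delta\phi_s)+g_s(\phi_s)\big]ds=\int_0^t\!\!\int\phi\,\bar\sigma(X)\,dW. \tag{2.5}
$$

### 2.3. Interlacing families of solutions

Let $\mathcal A$ be the countable algebra of subsets of $\mathbb R_+\times\mathbb R$ generated by the sets $[s,\infty)\times\mathbb R$ and $\mathbb R_+\times[x,\infty)$, with $s$ and $x$ dyadic rationals. For $B\in\mathcal A$ and a color $i\in\{1,\dots,N\}$, write $B^i=\{i\}\times B$.

A *pattern* is a set $A=\bigcup_iA(i)^i$ with all $A(i)\in\mathcal A$. Its source is $g_A=\psi\sum_i1_{A(i)}$. The pattern is *complete* if the sets $A(i)$ partition $\mathbb R_+\times\mathbb R$, in which case $g_A=\psi$.

**Proposition 2.2.** *There is a filtered probability space carrying a white noise $W$ and processes $X^A,\widetilde X^A$, indexed by the patterns, with the following properties.*

*(i) $X^A$ is a solution with source $g_A$ driven by $W$.*

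*(ii) If $A\subset A'$, then $X^A\le X^{A'}$.*

*(iii) Let $r$ be an integer power of $2$. Let $B\in\mathcal A$ be a bounded rectangle in $[0,t-r^2]\times\mathbb R$ with area $|B|\ge r^3$. Then, for $i\ne i'$,*
$$
\mathbb E\big[X_t^{B^i}(1)\wedge X_t^{B^{i'}}(1)\big]\le C|B|^2r^{-3}\mathcal K(r).
$$

*(iv) $\widetilde X^A$ solves the equation with source $g_A$, coefficient $\sigma$ and noise $W$. It equals $X^A$ on $[0,T]$ whenever $\sup_{[0,T]\times\mathbb R}X^A<u_0$.*

The proof is in Section 5. We will use two consequences without further comment.

First, if $A\subset A'$ and $g_A=g_{A'}$ before time $t$, then $X^A=X^{A'}$ on $[0,t]$. Indeed, the two fields are ordered and have the same mean.

Second, let $A$ be a $\mathcal G_s$-measurable random pattern with finitely many values. Then $X^A$ is adapted on $[s,\infty)$ and solves the equation with source $g_A$ there. In particular, (2.2) and (2.3) hold from time $s$ on.

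## 3. Local separation of solutions

### 3.1. A basic result

We call a field *source-free on $[s,t]$* if it is adapted and solves the equation with $g=0$ on that interval. For an interval $J$, let $J^{(\rho)}$ be its open $\rho$-neighborhood. The next lemma, proved in Section 6, bounds the probability of charging a given region by a linear function of the earlier sources.

**Lemma 3.1.** *Fix $t,r>0$ and a bounded interval $J$, possibly a point. Put $r_k=2^kr$ and $Q_k=(t-r_k^2,t]\times J^{(r_k)}$. Let $V_0\ge V_1\ge\cdots\ge0$ be continuous fields such that $V_k$ is source-free on $[t-4r_k^2,t]$ and $V_k\equiv0$ for all large $k$. Then*
$$
\mathbb P(V_k\not\equiv0\text{ on }Q_k\text{ for some }k)\le C\sum_{k\ge0}\frac{\kappa(r_k)}{r_k^5}\,\mathbb E\iint_{Q_{k+1}}(V_k-V_{k+1}).
$$

### 3.2. Setup

Let $K\ge4$ and $r$ be integer powers of $2$, and set
$$
\tau=K^2r^2,\quad L=K^2r,\quad t_j=j\tau,\quad s_j=t_j+4r^2,\quad\varepsilon=K^{-1}+K^4\mathcal K(L).
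$$
By choosing first $K$ and then $r$, we can make $\varepsilon$, $L$ and $\tau$ tend to zero together. We denote this limit by $\varepsilon\to0$. The *grid intervals* are $[nL,(n+1)L)$, $n\in\mathbb Z$. The $j$th *layer* is the pattern $\Lambda_j=\{1,2\}\times[t_j,t_{j+1})\times\mathbb R$.

A *history* is a sequence of random patterns $\emptyset=A_0\subset A_1\subset\cdots$ such that $A_j$ is $\mathcal G_{t_j}$-measurable, $A_j$ takes finitely many values, and $A_{j+1}\setminus A_j\subset\Lambda_j$. Given a history, put
$$
V^j=X^{A_j},\qquad e_j=\frac1{\tau L}\sup_I\mathbb E\big[(V^{j+1}-V^j)_{t_{j+1}}(I)\big],
$$
where $I$ ranges over the grid intervals. Thus $e_j$ is the effective immigration rate in the $j$th layer. Since $V^{j+1}\le X^{A_j\cup\Lambda_j}$, (2.3) gives $e_j\le2\|\psi\|$.

After time $t_{l+1}$, the mean of $V^{l+1}-V^l$ evolves by the heat semigroup, which is an average of translations. Hence, for every interval $J$ of length at least $L$,
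$$
\mathbb E\big[(V^{l+1}-V^l)_s(J)\big]\le3\tau e_l|J|,\qquad s\ge t_{l+1}. \tag{3.1}
$$

Fix $j$ and a grid interval $I$. Define the block $B=[t_j,t_{j+1})\times I$ and its core $B_\circ=[s_j,t_{j+1}-r^2)\times I$. For $i=1,2$, put
$$
Y^i=X^{B_\circ^i}_{t_{j+1}}(I),\qquad Z^i=X^{A_j\cup(\Lambda_j\setminus B^{3-i})}_{t_{j+1}}(I). \tag{3.2}
$$
The variable $Z^i$ bounds the mass left in $I$ when only color $i$ is used in $B$, whatever is done in the other blocks of the layer.

**Lemma 3.2.** *There is an event $\Gamma\in\mathcal G_{s_j}$ such that, with $\max\emptyset=0$,*
$$
\mathbb P(\Gamma^c)\le C\varepsilon+C\sum_{n\in\mathbb Z}\kappa(2^n)\max\{e_l:t_{l+1}\le t_{j+1}-4^{n+1}\}, \tag{3.3}
$$
$$
\mathbb E[Z^1\wedge Z^2;\Gamma]\le C\varepsilon\tau L. \tag{3.4}
$$

*Proof.* *Step 1.* Let $r_k=2^kr$. Let $j(k)$ be the largest $l\ge0$ with $t_l\le s_j-4r_k^2$, or $0$ if there is none. Put $V_k=V^{j(k)}$, so that $V_0=V^j$. These fields satisfy the assumptions of Lemma 3.1 with $t=s_j$ and $J=I^{(L)}$. Let $\Gamma$ be the event that $V_k\equiv0$ on $Q_k$ for every $k$.

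Put $\bar e_k=\max\{e_l:l<j(k)\}$. We have $t_{j(k)}-t_{j(k+1)}\le\tau+12r_k^2$. So (3.1) gives, for $s\ge s_j-4r_k^2$ and every interval $J'$ of length at least $L$,
$$
\mathbb E[(V_k-V_{k+1})_s(J')]\le C(\tau+r_k^2)\,\bar e_k|J'|. \tag{3.5}
$$
By Lemma 3.1,
$$
\mathbb P(\Gamma^c)\le C\sum_k\kappa(r_k)\Big(1+\frac{\tau}{r_k^2}\Big)\Big(1+\frac L{r_k}\Big)\bar e_k .
$$
The terms with $r_k\le L$ contribute at most $CK^4\mathcal K(L)$, since $\bar e_k\le2\|\psi\|$. Each remaining term is at most $C\kappa(r_k)\bar e_k$. This proves (3.3).

*Step 2.* We bound the influence of the earlier layers on $\Gamma$. Put $\phi=P_{t_{j+1}-s_j}1_I$. Then $\phi(y)\le\exp(-\operatorname{dist}(y,I)^2/2\tau)$.

Write $V^j=\sum_k(V_k-V_{k+1})$. On $\Gamma$, the $k$th summand vanishes at time $s_j$ on $I^{(L+r_k)}$. Cut the complement of this set into intervals of length $L$ and apply (3.5). Since $L^2/\tau=K^2$, we get
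$$
\mathbb E[V^j_{s_j}(\phi);\Gamma]\le C\tau L\,e^{-K^2/2}\sum_k\Big(1+\frac{r_k^2}\tau\Big)e^{-r_k^2/2\tau}\le C\tau L\,e^{-K^2/2}\log K\le \frac{C\tau L}K. \tag{3.6}
$$

*Step 3.* Let $\widehat Y^i=X^{A_j\cup B_\circ^i}_{t_{j+1}}(I)$, so that $Y^i\le\widehat Y^i\le Z^i$. By (2.3),
$$\mathbb E[\widehat Y^i-Y^i\mid\mathcal G_{s_j}]=V^j_{s_j}(\phi).$$
The mean of $Z^i-\widehat Y^i$ comes from the sources in $B\setminus B_\circ$ and from those in the other blocks of the layer. Since $\int_{I^c}P_v1_I\le C\sqrt v$,
$$
\mathbb E[Z^i-\widehat Y^i]\le5\|\psi\|r^2L+C\tau^{3/2}\le C\tau L/K .
$$
Finally, $|B_\circ|\le\tau L=K^4r^3$, so Proposition 2.2(iii) gives
$$\mathbb E[Y^1\wedge Y^2]\le C\tau LK^4\mathcal K(r).$$
Now use $Z^1\wedge Z^2\le Y^1\wedge Y^2+\sum_i(Z^i-Y^i)$ together with (3.6). This proves (3.4). ∎

### 3.3. Immediate separation

Let $X^i$ be the solution whose pattern is all of $\mathbb R_+\times\mathbb R$ in color $i$.

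**Proposition 3.3.** *For $i\ne i'$, $\inf\{t:X^i_t\ne X^{i'}_t\}=0$ a.s.*

*Proof.* We may take the colors to be $1$ and $2$. Call the infimum $S$. Fix a dyadic $t>0$ and a dyadic interval $J$ on which $\psi$ is bounded away from zero. Use the history $A_j=\bigcup_{l<j}\Lambda_l$.

Let $t_{j+1}\le t$ and let $I\subset J$ be a grid interval. Since $e_l\le2\|\psi\|$, (3.3) gives $\mathbb P(\Gamma^c)\le C\varepsilon+C\mathcal K(\sqrt t)$. By monotonicity, $Y^i\le X^i_{t_{j+1}}(I)\le Z^i$. Hence
$$
|X^1_{t_{j+1}}(I)-X^2_{t_{j+1}}(I)|\ge Y^1-Z^1\wedge Z^2 .
$$
By (2.3), $\mathbb E[Y^1\mid\mathcal G_{s_j}]\ge c\tau L$, where $c>0$ depends only on $\psi$ and $J$. Integrate the last display over $\Gamma\cap\{S>t_j\}$, use (3.4), and sum over $I$ and $j$. We obtain
$$
\mathbb E\sum_{j<t/\tau}1_{\{S>t_j\}}\int_J|X^1_{t_{j+1}}-X^2_{t_{j+1}}|\,dx\ \ge\ t|J|\big(c\,\mathbb P(S>t)-C\varepsilon-C\mathcal K(\sqrt t)\big).
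$$
Only the index with $t_j<S<t_{j+1}$ contributes on the left. Since $X^1_S=X^2_S$, the left side tends to zero as $\varepsilon\to0$, by continuity and dominated convergence (see (2.4)). Thus $c\,\mathbb P(S>t)\le C\mathcal K(\sqrt t)$. Now let $t\to0$. ∎

## 4. Selection of solutions

### 4.1. Removing the immigration

We construct a particular history by induction. Given $A_j$, consider $Z^1$ and $Z^2$ from (3.2) for each grid interval $I$. Let $i(I)$ be the color giving the smaller value, with $i(I)=1$ in case of a tie. Set
$$
A_{j+1}=A_j\cup\bigcup_I\big([t_j,t_{j+1})\times I\big)^{i(I)} .
$$
If $I$ does not meet the support of $\psi$, then $Z^1=Z^2$ and $i(I)=1$. Hence $A_{j+1}$ is a $\mathcal G_{t_{j+1}}$-measurable pattern with finitely many values.

**Lemma 4.1.** *For this history, $e_j\le C_T\,\varepsilon$ whenever $t_{j+1}\le T$.*

*Proof.* Fix $j$ and $I$. The pattern $A_{j+1}$ is contained in the pattern defining $Z^{i(I)}$, so
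$$V^{j+1}_{t_{j+1}}(I)\le Z^1\wedge Z^2.$$
We use this bound on $\Gamma$.

On $\Gamma^c$ we use $V^{j+1}-V^j\le U:=X^{A_j\cup\Lambda_j}-V^j$. With $\phi$ as in the proof of Lemma 3.2, (2.3) gives
$$
\mathbb E[U_{t_{j+1}}(I)\mid\mathcal G_{s_j}]\le U_{s_j}(\phi)+2\|\psi\|\tau L,\qquad\mathbb E\,U_{s_j}(\phi)\le8\|\psi\|r^2L .
$$
Combining these bounds with Lemma 3.2 yields
$$
e_j\le C_1\varepsilon+C_1\sum_n\kappa(2^n)\max\{e_l:t_{l+1}\le t_{j+1}-4^{n+1}\}.
$$
By Lemma 2.1 and dominated convergence, we can choose $\lambda>0$, independent of $K$ and $r$, such that $C_1\sum_n\kappa(2^n)\exp(-\lambda4^{n+1})\le1/2$. The finite number $\beta=\sup_je^{-\lambda t_{j+1}}e_j$ then satisfies $\beta\le C_1\varepsilon+\beta/2$, and the lemma follows. ∎

Summing (3.1) over the layers, we obtain
$$
\mathbb E\,V^j_s(J)\le C_T\,\varepsilon|J|\qquad\text{for }t_j\le T,\ s\ge t_j,\ |J|\ge L. \tag{4.1}
$$

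**Proposition 4.2.** *Let $T,\delta>0$ and let $D\subset\mathbb R_+\times\mathbb R$ be finite. Almost surely, there is a complete pattern $A$ such that $\sup_{t\le T}\|X^A_t\|_{\rm rap}<\delta$ and $X^A=0$ on $D$.*

*Proof.* We may assume that $T$ is an integer, that $D\subset(0,T]\times\mathbb R$, and that $\tau\le1$. Let $X^*$ be the solution whose pattern is $A_{T/\tau}$ before time $T$ and has color $1$ afterward. This pattern is random but complete. It therefore suffices to show that $X^*$ has the two properties with probability tending to $1$ as $\varepsilon\to0$.

For $s=t_l\le T$, let $\widehat X^s$ be the solution with pattern $A_l\cup\bigcup_{j\ge l}\Lambda_j$. It is adapted from time $s$ on, and
$$
X^*\le\widehat X^s\le\widehat X^0,\qquad\widehat X^s_s=V^l_s .
$$
The law of $\widehat X^0$ does not depend on $K$ or $r$.

*Step 1. Smallness.* Fix $R,\eta>0$. Let $q\in[\tau,1]$ be a power of $2$ with $4q\|\psi\|\le\eta/3$. For each $s\in q\mathbb Z_+$ with $s\le T$, apply (2.2) to $\widehat X^s$ on $[s+q,s+2q]\times[-R,R]$. When $s=0$, apply it on $[0,2q]\times[-R,R]$, where the first term vanishes.

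The first term in (2.2) is at most
$$
Cq^{-1/2}\int\exp\big(-\operatorname{dist}(y,[-R,R])^2/4q\big)V^l_s(y)\,dy ,
$$
whose mean is at most $C_{q,R,T}\,\varepsilon$ by (4.1). The source term is at most $\eta/3$. The stochastic term satisfies (2.4), because its integrand is bounded by $C(1+\widehat X^0)$. A union bound over $s$ gives
$$
\mathbb P\Big(\sup_{[0,T]\times[-R,R]}X^*>\eta\Big)\le C_{q,R,T,\eta}\,\varepsilon+C_{R,T,\eta}\,q .
$$
Letting $\varepsilon\to0$ and then $q\to0$, we see that this supremum tends to zero in probability. Moreover,
$$
|X^*_t|_\lambda\le e^{\lambda R}\sup_{[-R,R]}X^*_t+e^{-R}|\widehat X^0_t|_{\lambda+1}.
$$
Hence $\sup_{t\le T}\|X^*_t\|_{\rm rap}\to0$ in probability.

*Step 2. Vanishing.* Fix $(t,x)\in D$ and a power $\rho$ of $2$ with $5\rho^2<t$. Assume that $L\le\rho$, so that $\tau\le\rho^2$. For an integer $n\ge1$ and $0\le k\le n$, put $r_k=2^{k-n}\rho$ and choose a dyadic time $v_k\in[t-5r_k^2,t-4r_k^2]$. We take $v_n$ to be a grid time $s=t_l$ that does not depend on $n$.

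For $k\le n$, let $V_k$ be the solution with pattern $A_l\cup(\{1,2\}\times[s,v_k)\times\mathbb R)$. For $k>n$, let $V_k=0$. If $k<n$, the mean of $V_k-V_{k+1}$ is at most $32\|\psi\|r_k^2$ everywhere. The field $V_n=V^l$ satisfies (4.1). So Lemma 3.1 with $J=\{x\}$ gives
$$
\mathbb P(V_0(t,x)>0)\le C\mathcal K(\rho)+C_{\rho,T}\,\varepsilon .
$$
As $n\to\infty$, $V_0(t,x)\to\widehat X^s(t,x)$ in $L^1$, because the difference is nonnegative and has mean at most $10\|\psi\|r_0^2$. The same bound therefore holds for $\widehat X^s(t,x)$, and hence for $X^*(t,x)$. Let $\varepsilon\to0$ and then $\rho\to0$. ∎

### 4.2. Proofs of the main theorems

By Proposition 2.2(iv), Propositions 3.3 and 4.2 also hold for the solutions $\widetilde X^A$. For the first, note that every solution stays below $u_0$ for a positive time. For the second, decrease $\delta$ and increase $T$ if necessary. When $A$ is complete, $\widetilde X^A$ solves (1.1). This proves Theorem 2(b). In the rest of this section we drop the tilde.

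*Proof of Theorem 2(a).* Add to the space an independent white noise $W'$. For each complete pattern $A$, define
$$
W^A=1_{\{X^A>0\}}\cdot W+1_{\{X^A=0\}}\cdot W' .
$$
By Lévy's theorem, $W^A$ is a white noise. Since $\sigma(0)=0$, the pair $(X^A,W^A)$ solves (1.1).

Choose one of the countably many pairs $(X^A,W)$, $(X^A,W^A)$ by an independent $\mathcal G_0$-measurable index that gives each pair positive probability. The result $(X,\widehat W)$ is a solution, and $\widehat W$ is independent of the index.

Let $E$ be the set of paths in (P1). By Proposition 4.2, $\sum_A\mathbb P(X^A\in E\mid W)\ge1$ a.s. The conditional law of $X$ given $\widehat W=w$ dominates a positive multiple of the conditional law of each $X^A$ given $W=w$. This proves (P1).

Now suppose that $F(X)=G(\widehat W)$ a.s. Composing with $\arctan$, we may assume that $G$ is bounded. For every complete pattern $A$,
$$G(W)=F(X^A)=G(W^A)\quad\text{a.s.}$$
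Itô's representation theorem provides square-integrable predictable integrands $H$ and $H^A$ such that
$$
G(W)-\mathbb EG(W)=\iint H\,dW=\iint H^A\,dW^A .
$$
The second moment of the difference of these two integrals is
$$
0=\mathbb E\iint\Big[\big(H-H^A1_{\{X^A>0\}}\big)^2+(H^A)^21_{\{X^A=0\}}\Big]dx\,dt .
$$
Hence $H=0$ on $\{X^A=0\}$, up to a $\mathbb P\otimes dt\,dx$-null set. By Proposition 4.2 and Fubini's theorem, these countably many sets cover almost all of $\Omega\times\mathbb R_+\times\mathbb R$. Thus $H=0$, and $G(W)$ is constant. This proves (P2). ∎

*Proof of Theorem 2(c).* We first recall Cherny's argument [4] that the joint law of $(X,W)$ is unique. Given a solution and an independent noise $W'$, define the white noise
$$W^\circ=1_{\{\sigma(X)=0\}}\cdot W+1_{\{\sigma(X)>0\}}\cdot W'.$$
For deterministic $f\in L^2(\mathbb R_+\times\mathbb R)$, weight $\mathbb P$ by $\exp(W^\circ(f)-\|f\|_2^2/2)$. This gives $W$ the drift $f1_{\{\sigma(X)=0\}}$, which does not enter (1.2). So the law of $X$ is unchanged. These exponentials are total in $L^2$ of the noise $W^\circ$, and therefore $X$ is independent of $W^\circ$.

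The noise $W$ is recovered from the martingale measure of $X$ on $\{\sigma(X)>0\}$, and from $W^\circ$ elsewhere. Hence the law of $(X,W)$ is unique, and (P1) and (P2) follow from part (a).

Let $\pi$ be the conditional law of $(X_s)_{s\le t}$ given $W$. Each of the $N$ solutions in part (b) has this conditional law, and their restrictions to $[0,t]$ are a.s. distinct. So, almost surely, $N\pi(\{\xi\})\le1$ for every path $\xi$. Since $N$ is arbitrary, (P3) follows. ∎

*Proof of Theorem 1.* The coefficient $\sqrt u$ satisfies (1.3), and the law of $X$ is unique. So Theorem 2(c) gives (P1)–(P3).

Take $X$ and $Y$ to be conditionally independent copies given $W$. By the Yamada–Watanabe construction (see [6]), they are solutions for a common filtration. By (P3), they a.s. differ on every interval $[0,t]$. If $F(X)=F(Y)$ a.s., then the conditional law of $F(X)$ given $W$ is a point mass, and $F(X)$ is constant by (P2). ∎

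*Proof of Corollary 3.* For $\gamma<3/4$, apply Theorem 2(a). For $\gamma\in[3/4,1]$, the main theorem of [8] shows that the equation with drift $\psi$ and coefficient $|u|^\gamma$ has a pathwise unique strong solution. ∎

## 5. Proof of Proposition 2.2

We use the comparison theorem in the following form. Suppose the coefficient is Lipschitz on $\mathbb R$ and vanishes at $0$. Then the equation with any source has a pathwise unique nonnegative solution, and this solution is nondecreasing in the source. See [9] and [15, Section 2]; it also follows from [8, Proposition 2.1] applied to the difference of two solutions. We also need a standard compactness lemma.

**Lemma 5.1.** *For each $n$, let $(X^{n,\alpha})_\alpha$ be a countable family of solutions driven by one noise $W^n$. Suppose that, for each $\alpha$:*

* *the sources are uniformly bounded, vanish outside a fixed strip $|x|\le R$, and converge weakly;*
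* *the coefficients have uniform linear growth and converge locally uniformly.*

*Then $(W^n,(X^{n,\alpha})_\alpha)$ converges in law along a subsequence. The limit is a family of solutions driven by one noise, with the limiting sources and coefficients.*

*Proof.* For fixed $\alpha$, the moment and increment bounds of Section 2.2 are uniform in $n$. By (2.2), the mean of $X^{n,\alpha}(t,x)$ is at most $C_{\lambda,T}e^{-\lambda|x|}$ for every $\lambda$. The Cauchy–Schwarz inequality then gives, for $z=(t,x)$ and $|z-z'|\le1$ with times in $[0,T]$,
$$
\mathbb E|X^{n,\alpha}(z)-X^{n,\alpha}(z')|^p\le C_{p,\lambda,T}\,e^{-\lambda|x|}|z-z'|^{(2p-1)/8}.
$$
Kolmogorov's criterion yields tightness in $C(\mathbb R_+,C_{\rm rap})$.

Take a subsequential limit, with the filtration generated by all its components. By uniform integrability, $W$ is a white noise for this filtration. Likewise, the left side of (2.5) is a martingale with the same quadratic variation, and the same covariations with $W$, as the corresponding right side. The difference of the two sides therefore has zero quadratic variation. ∎

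Equip $\mathbb R^2$ with the metric $d((s,x),(s',x'))=|s-s'|^{1/2}\vee|x-x'|$, and let $\mathsf B(c,\rho)$ denote its closed balls. The following lemma is proved in Section 6.

**Lemma 5.2.** *Let $U,U'$ be solutions driven by the same noise. Suppose their sources have total masses $w,w'$ and are supported in $\mathsf B(c,\rho)$ and $\mathsf B(c',\rho)$, where $d(c,c')>6\rho$. If $t$ exceeds the time coordinates of $c$ and $c'$ by more than $9\rho^2$, then*
$$
\mathbb E[U_t(1)\wedge U'_t(1)]\le Cww'\kappa(\rho)\rho^{-3}.
$$

*Proof of Proposition 2.2.* *Step 1. Pulses.* Let $\vartheta$ be a small power of $2$. Divide $\mathbb R_+\times\mathbb R$ into the cells $[a\vartheta^2,(a+1)\vartheta^2)\times[b\vartheta,(b+1)\vartheta)$, with integers $a\ge0$ and $b$. To each cell and each color $i$, attach the center
$$
c=\Big(\big(a+\tfrac12\big)\vartheta^2,\ \big(b+\tfrac{2i-1}{2N}\big)\vartheta\Big).
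$$
Distinct centers are at distance at least $\vartheta/N$. The *pulse* at $c$ is the source that is constant on $\mathsf B(c,\vartheta/(8N))$, vanishes elsewhere, and has total mass $w_c=\iint_{\rm cell}\psi\le\|\psi\|\vartheta^3$.

For a pattern $A$, let $g_A^\vartheta$ be the sum, over all colors $i$, of the pulses of color $i$ in the cells contained in $A(i)$. These sources are uniformly bounded and increasing in $A$. They converge weakly to $g_A$ as $\vartheta\to0$.

*Step 2. An ordered family.* Fix $\vartheta$. Approximate $\sigma$ and $\bar\sigma$ by their piecewise linear interpolations on the grid $(u_0/n)\mathbb Z_+$, made constant on $(-\infty,0]$ and on $[n+u_0,\infty)$. These approximations are Lipschitz and agree on $[0,u_0]$.

Solve both Lipschitz equations with one noise, for every source $g_A^\vartheta$ and every single pulse. The solutions are ordered as their sources are. They also have the agreement property in (iv), by local pathwise uniqueness. Both properties define closed sets of paths.

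Lemma 5.1 now gives a family with the same properties for the coefficients $\bar\sigma$ and $\sigma$. Write $X^{A,\vartheta}$ and $U^c$ for its members with coefficient $\bar\sigma$ and with sources $g_A^\vartheta$ and the pulse at $c$, respectively.

*Step 3. Mass balance.* Let $B,r,t,i,i'$ be as in (iii). Take $\vartheta\le r$ so small that $B$ is a union of cells. Let $c$ range over the centers in $B$ of colors $i$ and $i'$, and put
$$y_c=U^c_t(1),\qquad y=X^{B^i,\vartheta}_t(1),\qquad y'=X^{B^{i'},\vartheta}_t(1).$$
By the ordering, $y\vee y'\ge\max_cy_c$. By (2.3), $\mathbb E[y+y']=\mathbb E\sum_cy_c$. Therefore
$$
\mathbb E[y\wedge y']\le\mathbb E\Big[\sum_cy_c-\max_cy_c\Big]\le\sum_{c\ne c'}\mathbb E[y_c\wedge y_{c'}] .
$$
Apply Lemma 5.2 to each pair with $\rho=(d(c,c')\wedge r)/8$.

For fixed $c$, the other pulses centered within distance $2^n$ of $c$ have total mass at most $C2^{3n}$. So the centers with $2^{n-1}<d(c,c')\le2^n\le r$ contribute at most $Cw_c\kappa(2^n)$. The centers at distance greater than $r$ contribute at most $Cw_c|B|\kappa(r)r^{-3}$. Since $\sum_cw_c\le2\|\psi\||B|$ and $|B|\ge r^3$, we get
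$$
\mathbb E[y\wedge y']\le C|B|^2r^{-3}\mathcal K(r).
$$

*Step 4.* Let $\vartheta\to0$ and apply Lemma 5.1 again. Properties (i), (ii) and (iv) hold in the limit. Property (iii) follows from Step 3 and Fatou's lemma. ∎

## 6. Some properties of support processes

This section uses only Sections 2.1 and 2.2.

**Lemma 6.1.** *Let $M$ be a continuous local martingale with $M_0=0$ and $\inf_sM_s\ge-\xi$, where $\xi\ge0$ is a bounded random variable. Then $\mathbb P(\langle M\rangle_\infty\ge\lambda^2)\le4\,\mathbb E\xi/\lambda$ for all $\lambda>0$.*

*Proof.* Let $\nu$ be the first time at which $|M|=\lambda$. The stopped process is a bounded martingale, so $\mathbb E|M_\nu|=2\,\mathbb EM_\nu^-\le2\,\mathbb E\xi$. Hence $\mathbb P(\nu<\infty)\le2\,\mathbb E\xi/\lambda$ and $\mathbb E\langle M\rangle_\nu=\mathbb EM_\nu^2\le2\lambda\,\mathbb E\xi$. Markov's inequality completes the proof. ∎

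For $z=(t,x)$, let $Q(z,\rho)=(t-\rho^2,t]\times(x-\rho,x+\rho)$. Let $U$ be a nonnegative continuous field adapted on $[t-4\rho^2,t]$, and let $\zeta$ be a stopping time. We say that $U$ is *free in $Q(z,2\rho)$ up to $\zeta$* if the following holds for every smooth $\phi$ on $Q(z,2\rho)$ that vanishes near its bottom and sides. The process
$$
M^\phi_s=U_s(\phi_s)-\int_{t-4\rho^2}^sU_v(\partial_v\phi_v+\tfrac12\Delta\phi_v)\,dv,
$$
stopped at $\zeta$, is a local martingale with quadratic variation at least $\iint_{\{v<s\wedge\zeta\}}\phi^2\omega(U)^2$. By (2.5), a solution whose source vanishes in $Q(z,2\rho)$ is free there.

**Lemma 6.2.** *If $U$ is free in $Q(z,2\rho)$ up to $\zeta$, then*
$$
\mathbb P\big(U\not\equiv0\text{ on }Q(z,\rho)\cap\{s<\zeta\}\big)\le C\,\frac{\kappa(\rho)}{\rho^5}\,\mathbb E\iint_{Q(z,2\rho)\cap\{s<\zeta\}}U ,
$$
*where $C$ is an absolute constant.*

*Proof.* Rescale space by $\rho$, time by $\rho^2$, and $U$ by $h=h(\rho)$. Since $\rho\,\omega(h)^2=h^2$, the function $\omega(v)^2$ is replaced by $\omega(hv)^2/\omega(h)^2$.

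By (2.1), this function is at least $\min\{v^{7/4},v\}$. It therefore dominates the convex function $\Phi$ that equals $v^{7/4}/2$ on $[0,1]$ and continues linearly with slope $7/8$. Since $1/(h\rho^3)=\kappa(\rho)\rho^{-5}$, it suffices to prove the rescaled inequality, in which the radius is $1$ and the factor $\kappa(\rho)\rho^{-5}$ is absent.

For $k\ge0$, put
$$
D_k=Q(z,1+2^{-k}),\quad\ell_k=\iint_{D_k\cap\{s<\zeta\}}U,\quad\mu_k=2^{-24k},\quad p_k=\mathbb E[1\wedge(\ell_k/\mu_k)] .
$$
Choose a test function $\phi$ on $D_k$, vanishing near its bottom and sides, with $\phi=1$ on $D_{k+1}$, $\phi\ge0$ and $|\partial_s\phi+\frac12\Delta\phi|\le C4^k$. Stop $M^\phi$ at $\zeta$, or earlier if the running integral of $U$ over $D_k$ reaches $\mu_k$. Since $U\ge0$, the stopped process is bounded below by $-C4^k(\ell_k\wedge\mu_k)$.

Let $0<y\le1$, and suppose that $\ell_k<\mu_k$ and $\ell_{k+1}>y$. Since $1\le|D_{k+1}|\le16$, Jensen's inequality shows that the total quadratic variation of the stopped process is at least
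$$|D_{k+1}|\,\Phi(y/|D_{k+1}|)\ge y^{7/4}/16.$$
Lemma 6.1 therefore gives
$$
\mathbb P(\ell_{k+1}>y)\le\mathbb P(\ell_k\ge\mu_k)+C4^k\mu_kp_k\,y^{-7/8}.
$$
Now average over $y\in(0,\mu_{k+1})$ and use $\mathbb P(\ell_k\ge\mu_k)\le p_k$. We get
$$
p_{k+1}\le p_k\big(1+C4^k\mu_k\mu_{k+1}^{-7/8}\big)\le p_k(1+C2^{-k}).
$$
Hence $\sup_kp_k\le Cp_0\le C\,\mathbb E\ell_0$.

On the event in the statement, $\inf_k\ell_k>0$ by continuity, so $\ell_k/\mu_k\to\infty$. Fatou's lemma completes the proof. ∎

*Proof of Lemma 3.1.* Let $\zeta_k$ be the first time at which $V_k$ is nonzero in $Q_k$, with $\inf\emptyset=\infty$. Consider the largest $k$ for which $\zeta_k$ is finite. This shows that the event in the lemma is contained in $\bigcup_k\{\zeta_k<\infty,\ \zeta_{k+1}=\infty\}$.

Cover $Q_k$ by cylinders $Q((t,x),r_k)$ whose doubles lie in $Q_{k+1}$ and have bounded overlap. Apply Lemma 6.2 to $V_k$ in each cylinder, with $\zeta=\zeta_{k+1}$. Before this time, $V_k=V_k-V_{k+1}$ in $Q_{k+1}$. Summing over the cylinders and over $k$ proves the lemma. ∎

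*Proof of Lemma 5.2.* We may assume that $w,w'>0$. For $j=2,3$, let $S_j$ be the first time at which $U$ is nonzero outside $\mathsf B(c,j\rho)$. Define $S'_j$ in the same way from $U'$ and $c'$.

*Step 1. Exit probabilities.* Let $T_j$ be the first time at which $U$ is nonzero in the shell $\mathsf B(c,(j+1)\rho)\setminus\mathsf B(c,j\rho)$. Choose a smooth $\chi\ge0$ that vanishes on $\mathsf B(c,j\rho)$, equals $1$ outside $\mathsf B(c,(j+1)\rho)$, and has derivatives supported in the shell. By (2.5), $U_s(\chi_s)$ stopped at $T_j$ is a nonnegative local martingale starting from zero. It therefore vanishes, and $S_j=T_j$ a.s.

Cover the shell by a bounded number of cylinders of radius $\rho/4$ whose doubles lie in
$$\Sigma_j=\mathsf B(c,(j+2)\rho)\setminus\mathsf B(c,(j-1)\rho).$$
The source of $U$ vanishes on $\Sigma_j$. So Lemma 6.2 gives, for every stopping time $\zeta$,
$$
\mathbb P(S_j<\zeta)\le C\kappa(\rho)\rho^{-5}\,\mathbb E\iint_{\Sigma_j\cap\{s<\zeta\}}U . \tag{6.1}
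$$
The same inequality holds under any probability measure $\mathbb Q\ll\mathbb P$ for which $U$ is free up to $\zeta$ in these doubled cylinders.

Take $j=3$ and $\zeta=S_2+\eta$ in (6.1). Since $U$ vanishes on $\Sigma_3$ before $S_2$, the right side tends to zero as $\eta\to0$. Thus $S_2<S_3$ a.s. on $\{S_3<\infty\}$. The same holds for $U'$.

*Step 2. Size-biasing.* Put $\zeta=S_3\wedge S'_3\wedge t$ and $d\mathbb Q=w'^{-1}U'_t(1)\,d\mathbb P$. By (2.3) and (2.5), the density process of $\mathbb Q$ is
$$1+w'^{-1}\int_0^{s\wedge t}\!\!\int\bar\sigma(U')\,dW .$$
Before $\zeta$, the fields $U$ and $U'$ are supported in disjoint balls, so $\bar\sigma(U)\bar\sigma(U')=0$. The martingales in (2.5) for $U$, stopped at $\zeta$, are therefore orthogonal to the density process. They remain local martingales under $\mathbb Q$, with the same quadratic variations.

Taking the test function $1$ gives $\mathbb E^{\mathbb Q}U_{s\wedge\zeta}(1)\le w$. The set $\Sigma_2$ has time extent $32\rho^2$. So (6.1), applied under $\mathbb Q$, yields
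$$
\mathbb E[U'_t(1);S_2<\zeta]=w'\,\mathbb Q(S_2<\zeta)\le Cww'\kappa(\rho)\rho^{-3}. \tag{6.2}
$$
By symmetry, $\mathbb E[U_t(1);S'_2<\zeta]$ satisfies the same bound.

*Step 3.* If $U_t(1)$ and $U'_t(1)$ are both positive, then $S_3\le t$ and $S'_3\le t$. By Step 1, either $S_2<\zeta$ or $S'_2<\zeta$. Hence
$$
U_t(1)\wedge U'_t(1)\le U'_t(1)1_{\{S_2<\zeta\}}+U_t(1)1_{\{S'_2<\zeta\}},
$$
and (6.2) completes the proof. ∎
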